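\documentclass{amsart}
\usepackage{amssymb,mathrsfs}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[subsection]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Example}[Theorem]{Example}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\defn}[1]{\textit{\textbf{#1}}}
\newcommand{\OM}{\mathscr O}
\newcommand{\PR}{\mathscr P}
\newcommand{\A}{\mathcal A}
\newcommand{\R}{\mathbb R}
\newcommand{\m}{\backslash}
\newcommand{\lev}{\operatorname{lev}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\wt}{\operatorname{wt}}

\begin{document}

\title{An Upper Bound Theorem for Levels in Oriented Matroids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the affine form of the Generalized Upper Bound Conjecture of
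Eckhoff, Linhart and Welzl: in an arrangement of $n$ halfspaces in $\R^d$,
the number of vertices lying outside at most $k$ of the halfspaces never
exceeds the corresponding number for the arrangement of hemispheres dual to
a cyclic polytope. The case $k=0$ is McMullen's Upper Bound Theorem. For
$k>0$ the statement was known for $d\leq4$, and up to a factor of $2$ in
general. The proof is valid for uniform oriented matroids. It follows that,
in every dimension and for all $k<n/(d+2)$, neighbourly polytopes maximize
the numbers of $(\leq k)$-sets and of $(\leq k)$-facets.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Take $n$ closed halfspaces in $\R^d$. Their bounding hyperplanes cut the
space into faces, and each face has a \emph{level}, the number of halfspaces
that fail to contain it. The faces of level $0$ make up a convex polyhedron.
One can speak in the same way of levels in an arrangement of hemispheres in
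$S^d$, or in the sphere that Folkman and Lawrence \cite{FL} attach to an
oriented matroid.

When levels are ignored, these faces are easy to count. The numbers of faces
and of chains of faces are determined by the lattice of flats, and Saliola
and Thomas \cite{ST} showed that this remains so for the spheres of all
oriented interval greedoids. The count by levels behaves differently. It
depends on the orientation even when the underlying matroid is uniform, so
one asks for its extreme values. At level $0$ the answer is McMullen's Upper
Bound Theorem \cite{McM}.

Eckhoff \cite{Eck}, Linhart \cite{Lin} and Welzl \cite{Wel} conjectured,
independently and in somewhat different forms, that McMullen's theorem extends
to all levels up to the middle one. Their \emph{Generalized Upper Bound
Conjecture} says that for $k\leq(n-d-1)/2$, the number of vertices of level at
most $k$ is bounded by
\begin{equation}\label{e:c}
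c(n,d,k)=\sum_{j=0}^{\lfloor d/2\rfloor}b_{j,k}
+\sum_{j=0}^{\lfloor (d-1)/2\rfloor}b_{j,k},
\end{equation}
where
\begin{equation}\label{e:b}
b_{j,k}=\binom{n-d-k-1+j}{j}\binom{d-j+k}{k}.
\end{equation}
This is the number of such vertices in the arrangement of hemispheres dual to
a cyclic polytope. Following Wagner \cite{Wag06,Wag08}, we distinguish an
\emph{affine} form of the conjecture, for halfspaces, from a stronger
\emph{spherical} form, for hemispheres.

For fixed $d$, the order of magnitude was found by Clarkson and Shor
\cite{CS}. The exact bound was proved for arrangements dual to point sets in
the plane by Peck \cite{Peck} and by Alon and Gy\H ori \cite{AG}, and for point
sets in $\R^3$ by Welzl \cite{Wel}. Linhart \cite{Lin} treated halfspaces in
dimension at most $4$, and Streltsova and Wagner \cite{SW1,SW2} settled the
spherical form in rank $3$ and corank $3$. In arbitrary dimension, the best
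result we know of is due to Wagner \cite{Wag06}. He proved the affine form up
to a factor of $2$, and hence the spherical form up to a factor of $4$.

In this paper we prove the affine form for all $n$, $d$ and $k$, both for
halfspaces and for uniform oriented matroids (Theorem~\ref{t:main} and
Corollary~\ref{c:main}).

Like Mulmuley \cite{Mul} and Wagner, we sort the vertices by their level and by
their index with respect to an objective function. Linear programming duality
splits the difference between the conjectured count and the true count into
two parts. One part enumerates the infeasible subsystems of the arrangement,
and the other does the same for a dual arrangement. The new idea is to study
each part separately. The first part makes no reference to the objective
function. When a constraint is removed, we may therefore use \emph{that
constraint} as the objective. This gives a recursion under restriction and
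contraction in which every term is nonnegative.

There are consequences on the sphere as well. For hemispheres in general
position we obtain the spherical form whenever $k<n/(d+2)$, for faces of every
dimension. This determines the maximum numbers of $(\leq k)$-sets and
$(\leq k)$-facets of $n$ points in $\R^d$ in that range. For all $k$, we prove
the spherical form exactly after summing over the levels, and up to a factor
of $2$ without summing. We do not settle the spherical form itself for
$k\geq n/(d+2)$.

\section{Levels}

This section contains only background. Our sources are
\cite[Chapters 3, 4 and 7]{OM} for oriented matroids and \cite{Wag08} for
levels.

\subsection{Oriented matroids}

An oriented matroid $\OM$ on a finite set is specified by its
\defn{covectors}, which are maps from that set to $\{0,+,-\}$. The negative of
a covector is a covector. We write $\alpha\circ\beta$ for the map that agrees
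with $\alpha$ where $\alpha$ is nonzero, and with $\beta$ elsewhere. We will
need the elimination axiom.
\begin{itemize}
\item[(E)] If $\alpha$ and $\beta$ are covectors with
$\alpha(e)=-\beta(e)\neq0$, then some covector vanishes at $e$ and agrees with
$\alpha\circ\beta$ wherever $\alpha$ and $\beta$ do not have opposite nonzero
signs.
\end{itemize}

Two sign vectors $\alpha$ and $\xi$ are \defn{orthogonal} if the products
$\alpha(e)\xi(e)$ either all vanish or include both signs. The \defn{vectors}
of $\OM$ are the sign vectors orthogonal to all covectors. They are the
covectors of the \defn{dual} $\OM^*$. We have $\OM^{**}=\OM$, and the ranks of
$\OM$ and $\OM^*$ add up to the size of the ground set.

The \defn{restriction} $\OM\m e$ and the \defn{contraction} $\OM/e$ are
obtained by forgetting the coordinate $e$. The covectors of $\OM\m e$ come from
all covectors of $\OM$, and its vectors come from the vectors of $\OM$ that
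vanish at $e$. For $\OM/e$ the roles of vectors and covectors are exchanged.
To \defn{reorient} $e$ is to negate the coordinate $e$ in all vectors and
covectors.

An oriented matroid of rank $d+1$ is \defn{uniform} if any $d+1$ elements are
independent. It then has the following properties.
\begin{itemize}
\item[(U1)] A nonzero covector has at most $d$ zeros. Each set of $d$ elements
is the zero set of exactly one pair $\pm\alpha$ of covectors. These covectors
are the \defn{cocircuits}.
\item[(U2)] A nonzero vector has at least $d+2$ nonzero entries. Each set of
$d+2$ elements is the support of exactly one pair $\pm\xi$ of vectors.
\item[(U3)] Replacing some zeros of a nonzero covector by arbitrary signs
yields a covector.
\item[(U4)] Its dual, restrictions, contractions and reorientations are
uniform. It can be extended by one element to a uniform oriented matroid of
the same rank.
\end{itemize}
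\emph{All oriented matroids below are uniform.}

\subsection{Faces and their levels}

Throughout, $E$ is a set of $n$ elements, called \defn{constraints}, and
$m=n-d$. The \defn{level} $\lev(\alpha)$ of a covector is the number of
$e\in E$ with $\alpha(e)=-$.

Let $\OM$ have rank $d+1$ and ground set $E$. Its \defn{faces} are its nonzero
covectors. A face with $d-s$ zeros has \defn{dimension} $s$, and faces of
dimension $0$ are \defn{vertices}.

For $n\geq d\geq0$, an \defn{affine oriented matroid} of dimension $d$ is a
pair $\A=(\OM,g)$, where $\OM$ has rank $d+1$ and ground set $E\cup\{g\}$, with
$g\notin E$. The faces of $\A$ are the faces $\alpha$ of $\OM$ with
$\alpha(g)=+$.

In both settings, $v^s_{\leq k}$ denotes the number of faces of dimension $s$
and level at most $k$. We write $v_{\leq k}$ for $v^0_{\leq k}$.

\subsection{Example: Halfspaces}\label{ss:half}

Let $\ell_e$, for $e\in E$, be nonconstant affine functions on $\R^d$. They
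define an arrangement of halfspaces $\{\ell_e\geq0\}$. A vertex is a point that
is the intersection of some of the hyperplanes $\{\ell_e=0\}$, and its level is
the number of $\ell_e$ that are negative there.

Identify $\R^d$ with the hyperplane $x_0=1$ in $\R^{d+1}$, extend the $\ell_e$
to linear forms, and put $\ell_g=x_0$. The arrangement is \defn{generic} if any
$d+1$ of these $n+1$ forms are linearly independent. The sign patterns of the
forms at the points of $\R^{d+1}$ are then the covectors of an affine oriented
matroid, which has the same vertices and levels as the arrangement.

\begin{Example}[Three half-lines]\label{x:lines}
Let $d=1$, $\ell_1=x$, $\ell_2=2-x$ and $\ell_3=x-1$. The vertices $x=1$ and
$x=2$ have level $0$. The vertex $x=0$ has level $1$.
\end{Example}

\subsection{Example: Hemispheres and point sets}\label{ss:points}

Take $n\geq d+1$ linear forms on $\R^{d+1}$, any $d+1$ of which are
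independent. They define an arrangement of hemispheres of $S^d$ \defn{in
general position}, and an oriented matroid of rank $d+1$ on $E$.

Points $p_e\in\R^d$ in general position give such forms, namely
$\ell_e(x_0,x)=x_0+\langle x,p_e\rangle$. The vertices of level $k$ correspond
to the \defn{$k$-facets}: oriented hyperplanes through $d$ of the points with
exactly $k$ points on the negative side. The $d$-dimensional faces of level $k$
correspond to the \defn{$k$-sets}: sets of $k$ points that can be strictly
separated from the others by a hyperplane.

An oriented matroid of rank $d+1$ on $E$ is \defn{neighbourly} if, for every
set of at most $d/2$ elements, some face of level $0$ vanishes on that set. For
a point set with $d\geq2$, this says that it is the vertex set of a neighbourly
polytope. The cyclic polytope is the standard example. There, $\R^{d+1}$ is the
space of polynomials of degree at most $d$, the form $\ell_e$ is evaluation at
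a real number $t_e$, and the required faces come from the polynomials
$\prod_{e\in Y}(t-t_e)^2$.

\subsection{The numbers $b_{j,k}$}

All series in this paper are formal power series in $y$ and $z$. Put
\[
Q_{m,d}(y,z)=\frac{(1-yz)^{m+d}}{(1-y)^m(1-z)^{d+1}}.
\]
The next lemma is a form of the Pfaff--Saalsch\"utz identity.

\begin{Lemma}\label{l:Q}
The coefficient of $y^jz^k$ in $Q_{m,d}$ is $b_{j,k}$.
\end{Lemma}

\begin{proof}
Regard binomial coefficients as polynomials in the upper argument. We prove the
statement for all integers $m$ and $d$ with $n=m+d\geq0$, by induction on $n$.
For $n=0$ the coefficient is
\[
(-1)^j\binom dj\binom{d+k}k=(-1)^j\binom{d+k}j\binom{d-j+k}k=b_{j,k}.
\]
For $n>0$, the identity $1-yz=(1-y)+y(1-z)$ gives
$Q_{m,d}=Q_{m-1,d}+yQ_{m,d-1}$. The coefficient is therefore
\[
\left[\binom{m-k-2+j}{j}+\binom{m-k-2+j}{j-1}\right]\binom{d-j+k}k=b_{j,k}.
\qedhere
\]
\end{proof}

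\section{Systems and Programs}

This section presents linear programming duality in a form suited to counting.
For oriented matroids, duality is due to Bland \cite{Bla} and to Folkman and
Lawrence \cite{FL}. We include a proof, which follows the familiar induction on
the number of inequalities (compare \cite{FT}).

\subsection{Systems}

A \defn{system} on $E$ is a pair $\sigma=(Y,Z)$ of disjoint subsets of $E$. One
should think of the constraints in $Y$ as equations and of those in $Z$ as
discarded. The elements of $W=E\m(Y\cup Z)$ are the \defn{inequalities} of
$\sigma$.

A covector \defn{satisfies} $\sigma$ if it is zero on $Y$ and nonnegative on
$W$. A vector \defn{fits} $\sigma$ if it is zero on $Z$ and nonnegative on $W$.
Nothing is required at elements outside $E$. If $\alpha$ satisfies $\sigma$ and
$\xi$ fits $\sigma$, then
\begin{equation}\label{e:products}
\alpha(e)\xi(e)\geq0\quad\text{for all }e\in E.
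\end{equation}

Let $\A=(\OM,g)$ be an affine oriented matroid. A system is \defn{infeasible}
in $\A$ if some vector $\xi$ with $\xi(g)=+$ fits it.

\begin{Lemma}\label{l:weak}
If a nonzero covector $\alpha$ with $\alpha(g)\geq0$ satisfies $\sigma$, then
$\sigma$ is not infeasible.
\end{Lemma}

\begin{proof}
Suppose $\xi$ fits $\sigma$ and $\xi(g)=+$. By \eqref{e:products} and
orthogonality, $\alpha$ vanishes on the support of $\xi$. This contradicts (U1)
and (U2).
\end{proof}

The \defn{weight} of a system $\sigma=(Y,Z)$ is
\[
\wt(\sigma)=\Big(\frac y{1-y}\Big)^{|Y|}\Big(\frac z{1-z}\Big)^{|Z|}.
\]
Summing over the three possibilities for each constraint, we get
\begin{equation}\label{e:all}
\sum_\sigma\wt(\sigma)=\frac{(1-yz)^n}{(1-y)^n(1-z)^n}.
\end{equation}

\subsection{Programs}

A \defn{program} over $\A=(\OM,g)$ is an oriented matroid $\PR$ of rank $d+1$
on $E\cup\{g,f\}$ with $\PR\m f=\OM$. The new element $f$ is the
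\defn{objective}. Programs exist by (U4).

A \defn{basis} is a set $B$ of $d$ constraints. Let $\alpha_B$ be the cocircuit
of $\PR$ with zero set $B$ and $\alpha_B(g)=+$. Let $\xi_B$ be the vector of
$\PR$ with support $B\cup\{g,f\}$ and $\xi_B(f)=+$. Their supports meet in
$\{g,f\}$, so orthogonality gives
\begin{equation}\label{e:value}
\xi_B(g)=-\alpha_B(f).
\end{equation}
The map $B\mapsto\alpha_B$ identifies the bases with the vertices of $\A$.
Define
\[
V(B)=\{e\in E\m B:\alpha_B(e)=-\},\qquad J(B)=\{e\in B:\xi_B(e)=-\}.
\]
The \defn{level} of $B$ is $\lev(B)=|V(B)|$, and its \defn{index} is
$\ind(B)=|J(B)|$. For halfspaces, the index counts the edges of the cone
$\{\ell_e\geq0:e\in B\}$ along which the objective increases.

A basis $B$ is \defn{optimal} for $\sigma=(Y,Z)$ if $\alpha_B$ satisfies
$\sigma$ and $\xi_B$ fits $\sigma$. Equivalently,
\[
J(B)\subseteq Y\subseteq B\qquad\text{and}\qquad V(B)\subseteq Z\subseteq E\m B.
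\]
Hence, for each basis $B$,
\begin{equation}\label{e:box}
\sum_{\sigma:\ B\text{ is optimal for }\sigma}\wt(\sigma)
=\frac{y^{\ind(B)}z^{\lev(B)}}{(1-y)^d(1-z)^m}.
\end{equation}

A system is \defn{unbounded} if it is satisfied by a covector $\alpha$ of $\PR$
with $\alpha(g)=0$ and $\alpha(f)=+$.

\subsection{The three alternatives}

\begin{Proposition}\label{p:three}
Let $\PR$ be a program over $\A$. For every system $\sigma$, exactly one of the
following holds.
\begin{enumerate}
\item $\sigma$ is infeasible.
\item $\sigma$ is unbounded.
\item $\sigma$ has an optimal basis.
\end{enumerate}
In the last case the optimal basis is unique.
\end{Proposition}

\begin{proof}
\emph{Step 1: The alternatives exclude one another.}
By (U1), a nonzero covector of $\PR$ remains nonzero on $E\cup\{g\}$. So
Lemma~\ref{l:weak} shows that (1) excludes (2) and (3). Suppose that $\alpha$
shows $\sigma$ to be unbounded and that $B$ is optimal. The products of $\alpha$
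and $\xi_B$ are nonnegative on $E$, zero at $g$ and positive at $f$. This
contradicts orthogonality.

\emph{Step 2: There is at most one optimal basis.}
Suppose $B\neq B'$ are both optimal. The symmetric difference of $B$ and $B'$
avoids $Y$ and $Z$. So $\xi_B$ and $\alpha_{B'}$ are positive on $B\m B'$, and
$\xi_{B'}$ and $\alpha_B$ are positive on $B'\m B$. Apply (E) to $\alpha_B$ and
$-\alpha_{B'}$ at $g$. The resulting covector $\beta$ is zero on
$(B\cap B')\cup\{g\}$, positive on $B'\m B$ and negative on $B\m B'$.
Orthogonality with $\xi_{B'}$ forces $\beta(f)=-$, while orthogonality with
$\xi_B$ forces $\beta(f)=+$.

\emph{Step 3: One of the alternatives holds.}
By a \emph{certificate} we mean a vector as in (1), a covector as in (2), or a
pair $(\alpha_B,\xi_B)$ as in (3). We use induction on the number of
inequalities.

Suppose there are none. If $|Y|=d$, then $Y$ is optimal. If $|Y|>d$, then (U2)
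gives a certificate supported on $g$ and $d+1$ elements of $Y$. If $|Y|<d$, then
(U1) gives a certificate whose zeros are $g$ and a set of $d-1$ constraints
containing $Y$.

Now let $e$ be an inequality of $\sigma$. Choose certificates $C_1$ for
$(Y\cup\{e\},Z)$ and $C_2$ for $(Y,Z\cup\{e\})$, and suppose that neither is a
certificate for $\sigma$. Then $C_1$ contains a vector that is negative at $e$,
so it has type (1), or type (3) with $e$ in the basis. Likewise $C_2$ contains
a covector that is negative at $e$, so it has type (2), or type (3) with $e$
outside the basis. After reorienting $e$, both are certificates for $\sigma$.
This contradicts Steps 1 and 2 for the reoriented program.
\end{proof}

Choosing any program over $\A$, we obtain the converse of Lemma~\ref{l:weak},
which is the Farkas Lemma.

\begin{Corollary}\label{c:farkas}
A system is infeasible if and only if it is satisfied by no nonzero covector
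$\alpha$ of $\OM$ with $\alpha(g)\geq0$.
\end{Corollary}

\section{Restriction and Contraction}

This section contains the main new step. Fix an affine oriented matroid
$\A=(\OM,g)$ of dimension $d$ with $n$ constraints. No objective is chosen.

\subsection{The defect series}

\begin{Definition}
Let $I_\A(y,z)$ be the sum of the weights of the infeasible systems of $\A$.
The \defn{defect series} of $\A$ is
\[
D_\A(y,z)=(1-y)^d(1-z)^{m-1}I_\A(y,z)=\sum_{j,k\geq0}\delta_{j,k}(\A)\,y^jz^k.
\]
\end{Definition}

\begin{Example}[Three half-lines]\label{x:defect}
In Example~\ref{x:lines}, an infeasible system with at most one equation has
$Y=\{1\}$, and has $Z=\varnothing$ or $Z=\{2\}$. These two systems have total
weight $y/((1-y)(1-z))$. So $D_\A\equiv y$ modulo $y^2$.
\end{Example}

\subsection{A constraint as the objective}

Suppose $n>d$ and let $e\in E$. Then $\A\m e=(\OM\m e,g)$ is an affine oriented
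matroid of dimension $d$. If $d\geq1$, then $\A/e=(\OM/e,g)$ is one of
dimension $d-1$.

The oriented matroid $\OM$ is itself a program over $\A\m e$, with objective
$e$. In this subsection, bases, levels and indices refer to that program. Let
$\varphi_{j,k}(\A,e)$ be the number of its bases $B$ with
\[
\ind(B)=j,\qquad\lev(B)=k,\qquad\alpha_B(e)=-.
\]
For a system $\sigma=(Y,Z)$ on $E\m\{e\}$, let $\sigma^+$ be the same pair
regarded as a system on $E$. Thus $e$ is an inequality of $\sigma^+$.

In the language of halfspaces, the next lemma says that a new inequality
$\ell_e\geq0$ destroys feasibility exactly when the maximum of $\ell_e$ is
negative. Observations of this kind are the basis of incremental algorithms for
linear programming, such as Seidel's \cite{Sei}.

\begin{Lemma}\label{l:new}
The system $\sigma^+$ is infeasible in $\A$ if and only if $\sigma$ is
infeasible in $\A\m e$ or has an optimal basis $B$ with $\alpha_B(e)=-$.
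\end{Lemma}

\begin{proof}
We go through the alternatives of Proposition~\ref{p:three} for $\sigma$.

If $\sigma$ is infeasible, then its certificate, extended by $0$ at $e$, shows
that $\sigma^+$ is infeasible.

If $\sigma$ is unbounded, then its certificate is zero at $g$ and positive at
$e$. It satisfies $\sigma^+$, so $\sigma^+$ is not infeasible by
Lemma~\ref{l:weak}.

Finally, let $B$ be optimal for $\sigma$. Since $e\notin B$, we have
$\alpha_B(e)\neq0$. If $\alpha_B(e)=+$, then $\alpha_B$ satisfies $\sigma^+$,
and again $\sigma^+$ is not infeasible. If $\alpha_B(e)=-$, then $\xi_B(g)=+$
by \eqref{e:value}. Since $\xi_B(e)=+$, the vector $\xi_B$ fits $\sigma^+$. So
$\sigma^+$ is infeasible.
\end{proof}

\begin{Proposition}\label{p:rec}
Suppose $n>d$ and $e\in E$. For $0\leq j\leq d$ and $k\geq0$,
\[
\delta_{j,k}(\A)=\delta_{j,k}(\A\m e)+\delta_{j-1,k}(\A/e)+\varphi_{j,k}(\A,e),
\]
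where the middle term is omitted if $j=0$.
\end{Proposition}

\begin{proof}
Sort the infeasible systems $(Y,Z)$ of $\A$ by the role of $e$.

Those with $e\in Z$ correspond to the infeasible systems of $\A\m e$, by the
description of the vectors of a restriction. Their total weight is
$\frac z{1-z}I_{\A\m e}$.

Those with $e\in Y$ have total weight $\frac y{1-y}I'$ for some power series
$I'$. If $d\geq1$, then $I'=I_{\A/e}$, by the description of the vectors of a
contraction.

The remaining ones are described by Lemma~\ref{l:new}. By
Proposition~\ref{p:three}, the two cases in that lemma are disjoint and the
optimal basis is unique. Apply \eqref{e:box} to $\A\m e$, which has $m-1$ in
place of $m$. The total weight of these systems is
\[
I_{\A\m e}+\frac{\sum_{j,k}\varphi_{j,k}(\A,e)\,y^jz^k}{(1-y)^d(1-z)^{m-1}}.
\]

Adding the three contributions and multiplying by $(1-y)^d(1-z)^{m-1}$ gives
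\[
D_\A=D_{\A\m e}+y\,(1-y)^{d-1}(1-z)^{m-1}I'
+\sum_{j,k}\varphi_{j,k}(\A,e)\,y^jz^k.
\]
The middle term is divisible by $y$, and it equals $yD_{\A/e}$ if $d\geq1$.
\end{proof}

\subsection{Nonnegativity}

\begin{Theorem}\label{t:pos}
Let $\A$ be an affine oriented matroid of dimension $d$. Then
$\delta_{j,k}(\A)\geq0$ for $0\leq j\leq d$ and all $k\geq0$.
\end{Theorem}

\begin{proof}
We use induction on $n$, for all $d\leq n$ at once. If $n=d$, then there are no
nonzero vectors by (U2), so $D_\A=0$. If $n>d$, apply Proposition~\ref{p:rec}.
The first two terms on its right side are nonnegative by induction, and the
third is the size of a set.
\end{proof}

\section{The Upper Bound Theorem for Levels}

\subsection{Vertices}

Here is the main result of the paper. Recall $c(n,d,k)$ from \eqref{e:c}.

\begin{Theorem}\label{t:main}
Let $\A$ be a uniform affine oriented matroid of dimension $d\geq1$ with $n$
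constraints. Then for $0\leq k<n-d$,
\[
v_{\leq k}(\A)\leq c(n,d,k).
\]
\end{Theorem}

For halfspaces, no general position is needed.

\begin{Corollary}\label{c:main}
For $0\leq k<n-d$, every arrangement of $n$ closed halfspaces in $\R^d$ has at
most $c(n,d,k)$ vertices of level at most $k$.
\end{Corollary}

In \S\ref{s:sphere} we will see that $c(n,d,k)$ is the value of $v_{\leq k}$
for every neighbourly oriented matroid, and that the bound is attained by
halfspaces whenever $n>(d+2)k$.

The theorem rests on the following bound for programs, which is proved in
\S\ref{ss:h}. Its case $j=0$ is Clarkson's bound on the number of local optima
\cite{Cla}, and its case $k=0$ is a cumulative form of McMullen's bound on the
$h$-vector.

\begin{Proposition}\label{p:rect}
Let $0\leq j\leq d$ and $0\leq k\leq m$. In any program over $\A$, the number of
bases of index at most $j$ and level at most $k$ is at most
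$b_{0,k}+b_{1,k}+\dots+b_{j,k}$.
\end{Proposition}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Choose a program over $\A$. By Proposition~\ref{p:rect}, the first sum in
\eqref{e:c} bounds the number of bases of level at most $k$ and index at most
$\lfloor d/2\rfloor$.

Reorienting $f$ gives a second program over $\A$. It has the same levels, and
$J(B)$ is replaced by $B\m J(B)$. The bases of level at most $k$ not yet counted
have index at most $d-\lfloor d/2\rfloor-1=\lfloor(d-1)/2\rfloor$ in the second
program. So their number is bounded by the second sum in \eqref{e:c}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:main}]
It is enough to make the arrangement generic without decreasing $v_{\leq k}$.
Replace each $\ell_e$ by $\ell_e+\varepsilon_e$, where the $\varepsilon_e$ are
small, positive and generic. Then no $d+1$ of the new hyperplanes have a common
point.

Let $x$ be a vertex of the original arrangement, and let
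$T=\{e:\ell_e(x)=0\}$. The polyhedron
$\{\ell_e+\varepsilon_e\geq0:e\in T\}$ contains $x$ and contains no line, so it
has a vertex $x'$. If the $\varepsilon_e$ are small, then $x'$ is close to $x$.
Hence $x'$ has the same level as $x$, and different vertices $x$ give different
vertices $x'$.

Each $x'$ lies on exactly $d$ of the new hyperplanes, and their normals are
independent. So $x'$ persists, with its level, under a further small
perturbation that makes the arrangement generic.
\end{proof}

\subsection{The $h$-matrix}\label{ss:h}

Let $\PR$ be a program over $\A$. Let $h_{j,k}$ be the number of its bases of
index $j$ and level $k$, and put $h(y,z)=\sum h_{j,k}y^jz^k$. These numbers form
the \defn{$h$-matrix} of Mulmuley \cite{Mul}.

The oriented matroid $(\PR/g)^*$ has rank $m+1$ and ground set $E\cup\{f\}$. So
\[
\A^*=\big((\PR/g)^*,f\big)
\]
is an affine oriented matroid of dimension $m$ with $n$ constraints.

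\begin{Proposition}\label{p:identity}
We have
\[
(1-z)\,Q_{m,d}(y,z)=h(y,z)+(1-z)\,D_\A(y,z)+(1-y)\,D_{\A^*}(z,y).
\]
\end{Proposition}

\begin{proof}
The vectors of $(\PR/g)^*$ come from the covectors of $\PR$ that vanish at $g$.
So $(Y,Z)$ is unbounded exactly when $(Z,Y)$ is infeasible in $\A^*$, and the
unbounded systems have total weight $I_{\A^*}(z,y)$. By
Proposition~\ref{p:three}, \eqref{e:all} and \eqref{e:box},
\[
\frac{(1-yz)^n}{(1-y)^n(1-z)^n}
=\frac{h(y,z)}{(1-y)^d(1-z)^m}+I_\A(y,z)+I_{\A^*}(z,y).
\]
Multiply by $(1-y)^d(1-z)^m$, and note that
$D_{\A^*}(z,y)=(1-z)^m(1-y)^{d-1}I_{\A^*}(z,y)$.
\end{proof}

\begin{Example}[Three half-lines]
In Example~\ref{x:lines}, take an objective that increases with $x$. Then
$h=1+y+yz$. A system is unbounded when $Y=\varnothing$ and $2\in Z$, so
$D_{\A^*}(z,y)=z/(1-z)$. By Example~\ref{x:defect}, the coefficient of $y$ in
Proposition~\ref{p:identity} reads
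\[
\frac{2-3z}{1-z}=(1+z)+(1-z)-\frac z{1-z}.
\]
\end{Example}

\begin{proof}[Proof of Proposition~\ref{p:rect}]
Divide the identity of Proposition~\ref{p:identity} by $(1-y)(1-z)$ and take
the coefficient of $y^jz^k$. By Lemma~\ref{l:Q},
\[
\sum_{i\leq j}b_{i,k}
=\sum_{i\leq j}\sum_{l\leq k}h_{i,l}
+\sum_{i\leq j}\delta_{i,k}(\A)+\sum_{l\leq k}\delta_{l,j}(\A^*).
\]
The dimension of $\A$ is $d\geq j$, and the dimension of $\A^*$ is $m\geq k$.
So the last two sums are nonnegative by Theorem~\ref{t:pos}.
\end{proof}

\subsection{Faces of higher dimension}

We call $\A$ \defn{$k$-bounded} if every nonzero covector that vanishes at $g$
has level greater than $k$. For $0\leq s\leq d$, put
\[
c^s(n,d,k)=\sum_{j=0}^d\ \sum_{t=0}^{\min(s,k)}
\binom jt\binom{d-j}{s-t}\,b_{\min(j,d-j),\,k-t}.
\]
In particular, $c^0(n,d,k)=c(n,d,k)$.

\begin{Theorem}\label{t:faces}
If $\A$ is $k$-bounded, then $v^s_{\leq k}(\A)\leq c^s(n,d,k)$ for
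$0\leq s\leq d$. Equality holds if no system $(Y,Z)$ with $|Y|\leq d/2$ is
infeasible.
\end{Theorem}

\begin{proof}
Choose a program over $\A$, and write $h_{j,\leq l}=h_{j,0}+\dots+h_{j,l}$.

A covector that satisfies $(Y,Z)$ has level at most $|Z|$. So no system with
$|Z|\leq k$ is unbounded, and $D_{\A^*}(z,y)$ is divisible by $z^{k+1}$.
Proposition~\ref{p:identity} then gives
\[
h_{j,\leq l}=b_{j,l}-\delta_{j,l}(\A)\qquad(l\leq k).
\]
The right side does not involve the program. Reorienting $f$ therefore shows
that $h_{j,\leq l}=h_{d-j,\leq l}$. By Theorem~\ref{t:pos},
\begin{equation}\label{e:hj}
h_{j,\leq l}\leq b_{\min(j,d-j),\,l}\qquad(0\leq j\leq d,\ l\leq k).
\end{equation}
If no system with $|Y|\leq d/2$ is infeasible, then $\delta_{j,l}(\A)=0$ for
$j\leq d/2$, and \eqref{e:hj} is an equality.

It remains to express $v^s_{\leq k}$ in terms of the $h$-matrix. For a basis
$B$ and $T\subseteq B$, let $\beta_{B,T}$ be the sign vector on $E\cup\{g\}$
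that equals $\xi_B$ on $T$ and $\alpha_B$ elsewhere. By (U3) it is a face of
$\A$. Its dimension is $|T|$, and its level is $\lev(B)+|T\cap J(B)|$.

Conversely, let $\beta$ be a face of level at most $k$, with zero set $Y$.
Reorient the constraints at which $\beta$ is negative, and consider the system
$(Y,\varnothing)$. It is not infeasible, by Lemma~\ref{l:weak}. It is not
unbounded, since a certificate would have level at most $k$ in the original
orientation. So it has a unique optimal basis. Now $B$ is optimal for this
system exactly when $Y\subseteq B$ and $\beta=\beta_{B,B\m Y}$. Thus $\beta$
equals $\beta_{B,T}$ for exactly one pair $(B,T)$. Sorting these pairs by
$j=\ind(B)$ and $t=|T\cap J(B)|$, we get
\[
v^s_{\leq k}(\A)=\sum_{j=0}^d\ \sum_{t=0}^{\min(s,k)}
\binom jt\binom{d-j}{s-t}\,h_{j,\leq k-t}.
\]
The theorem follows from \eqref{e:hj}.
\end{proof}

\section{Levels on the Sphere}\label{s:sphere}

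In this section $\OM$ has rank $d+1$ and ground set $E$, with $n\geq d+1$, and
faces are counted on the whole sphere.

\subsection{Sums over levels}

\begin{Theorem}\label{t:sum}
Let $d\geq1$ and $0\leq k<n-d$.
\begin{enumerate}
\item $v_{\leq k}(\OM)\leq2\,c(n,d,k)$.
\item $\sum_{l=0}^kv_{\leq l}(\OM)\leq\sum_{l=0}^kc(n,d,l)$.
\item If $\OM$ is neighbourly, then $v_{\leq k}(\OM)=c(n,d,k)$.
\end{enumerate}
\end{Theorem}

Part (3) is known (see \cite{Wag06}). We include it because it comes with the
proof of (2) and shows that (2) is sharp.

Call a system \defn{empty} if no nonzero covector of $\OM$ satisfies it. Put
\[
S_\OM(y,z)=(1-y)^d(1-z)^{m-2}\sum_{\sigma\text{ empty}}\wt(\sigma)
=\sum_{j,k\geq0}s_{j,k}(\OM)\,y^jz^k.
\]

\begin{Lemma}\label{l:S}
For $0\leq j\leq d$ and $k\geq0$, we have $s_{j,k}(\OM)\geq0$.
\end{Lemma}

\begin{proof}
We use induction on $n$, for all $0\leq d<n$ at once. Choose $g\in E$. Then
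$\A=(\OM,g)$ is an affine oriented matroid of dimension $d$ with $n-1$
constraints. Sort the empty systems $(Y,Z)$ of $\OM$ by the role of $g$.

Those in which $g$ is an inequality correspond to the infeasible systems of
$\A$, by Corollary~\ref{c:farkas}. They contribute $D_\A$ to $S_\OM$.

Those with $g\in Y$ contribute a multiple of $y$. If $d\geq1$, they correspond
to the empty systems of $\OM/g$, and the contribution is $yS_{\OM/g}$.

Now consider those with $g\in Z$. If $n=d+1$ there are none, because a
cocircuit with zero set $E\m\{g\}$ satisfies every such system. If $n>d+1$,
then nonzero covectors stay nonzero on $E\m\{g\}$. So these systems correspond
to the empty systems of $\OM\m g$, and they contribute $zS_{\OM\m g}$.

Altogether,
\[
s_{j,k}(\OM)=\delta_{j,k}(\A)+s_{j-1,k}(\OM/g)+s_{j,k-1}(\OM\m g),
\]
where the second term is omitted if $j=0$, and the third if $k=0$ or $n=d+1$.
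All terms are nonnegative, by Theorem~\ref{t:pos} and induction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:sum}]
(1) Use (U4) to extend $\OM$ by an element $g$. Every vertex of $\OM$ has a
nonzero sign at $g$. Apply Theorem~\ref{t:main} before and after reorienting
$g$.

(2) For $Z\subseteq E$, let $\Delta_Z$ be the simplicial complex of all
$Y\subseteq E\m Z$ such that $(Y,Z)$ is not empty. Define $h_j(Z)$ by
\[
\sum_jh_j(Z)\,y^j=(1-y)^d\sum_{Y\in\Delta_Z}\Big(\frac y{1-y}\Big)^{|Y|}.
\]
By \eqref{e:all},
\begin{equation}\label{e:hZ}
(1-z)^{m-2}\sum_Z\Big(\frac z{1-z}\Big)^{|Z|}\sum_jh_j(Z)\,y^j
=\frac{Q_{m,d}(y,z)}{1-z}-S_\OM(y,z).
\end{equation}

Let $N(Z)$ be the number of cocircuits of $\OM$ that have no zero in $Z$ and no
negative entry outside $Z$. A cocircuit has $m$ nonzero entries, so
\begin{equation}\label{e:NZ}
(1-z)^{m-2}\sum_Z\Big(\frac z{1-z}\Big)^{|Z|}N(Z)
=\frac1{(1-z)^2}\sum_{\alpha\text{ a cocircuit}}z^{\lev(\alpha)}.
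\end{equation}

Suppose $|Z|<m$. Then the restriction of $\OM$ to $E\m Z$ has rank $d+1$, and
$N(Z)$ is the number of $d$-element sets in $\Delta_Z$. If $\Delta_Z$ has any
member, then by (U3) this restriction has a positive covector, and $\Delta_Z$
consists of the zero sets of its nonzero nonnegative covectors. That complex is
a simplicial $(d-1)$-sphere \cite[Theorem 4.3.5 and \S9.1]{OM}. The
Dehn--Sommerville equations $h_j(Z)=h_{d-j}(Z)$ now give
\[
N(Z)=\sum_{j=0}^{\lfloor d/2\rfloor}h_j(Z)
+\sum_{j=0}^{\lfloor(d-1)/2\rfloor}h_j(Z).
\]
If $\Delta_Z$ has no members, both sides are zero.

Since $k<m$, only sets with $|Z|<m$ contribute to the coefficient of $z^k$ in
\eqref{e:hZ} and \eqref{e:NZ}. Comparing these coefficients and using
Lemma~\ref{l:Q}, we find
\begin{equation}\label{e:final}
\sum_{l=0}^kv_{\leq l}(\OM)=\sum_{l=0}^kc(n,d,l)
-\sum_{j=0}^{\lfloor d/2\rfloor}s_{j,k}(\OM)
-\sum_{j=0}^{\lfloor(d-1)/2\rfloor}s_{j,k}(\OM).
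\end{equation}
So (2) follows from Lemma~\ref{l:S}.

(3) If $\OM$ is neighbourly, then no system with $|Y|\leq d/2$ is empty. Hence
$s_{j,k}(\OM)=0$ for $j\leq d/2$ and all $k$. Take differences of
\eqref{e:final} for consecutive values of $k$.
\end{proof}

\subsection{Low levels}

\begin{Theorem}\label{t:low}
Consider $n\geq d+1$ hemispheres in general position in $S^d$, where $d\geq1$,
and let $0\leq k<n/(d+2)$. Then
\[
v^s_{\leq k}\leq c^s(n,d,k)\qquad\text{for }0\leq s\leq d,
\]
with equality if the arrangement is neighbourly.
\end{Theorem}

\begin{proof}
We first show that $0$ is not in the convex hull of the vertices of level at
most $k$. Otherwise, a minimal set of them has a positive linear dependence.
This set has $t$ elements, with $2\leq t\leq d+2$, and it spans a subspace of
dimension $t-1$. By general position, at most $d+2-t$ of the forms $\ell_e$
vanish on that subspace. Each of the other forms is negative on at least one
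of the $t$ vertices. So
\[
n\leq tk+d+2-t.
\]
The right side is at most $(d+2)k$ if $k\geq1$, and at most $d$ if $k=0$. Both
contradict the hypotheses.

Hence some linear form $\ell_g$ is positive at all vertices of level at most
$k$. We may choose it in general position with respect to the $\ell_e$, and it
then defines an affine oriented matroid $\A$. A point of $S^d$ of level at most
$k$ is a positive combination of the vertices of its face, and these vertices
have level at most $k$. So $\ell_g$ is positive at every such point. Therefore
$\A$ is $k$-bounded, and it has the same faces of level at most $k$ as the given
arrangement. The inequality follows from Theorem~\ref{t:faces}.

If the arrangement is neighbourly, then every system with $|Y|\leq d/2$ is
satisfied by a face of level $0$. By Lemma~\ref{l:weak}, no such system is
infeasible in $\A$. So Theorem~\ref{t:faces} gives equality.
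\end{proof}

For a cyclic polytope, the hyperplane $\ell_g=1$ in this proof carries an
arrangement of halfspaces that attains the bound of Corollary~\ref{c:main}. For
point sets, the cases $s=0$ and $s=d$ give the following, by \S\ref{ss:points}.

\begin{Corollary}
Let $n\geq d+1$ and $0\leq k<n/(d+2)$. A set of $n$ points in general position
in $\R^d$ has at most $c(n,d,k)$ $(\leq k)$-facets, and at most $c^d(n,d,k)$
$(\leq k)$-sets, the empty set included. The vertex set of any neighbourly
polytope with vertices in general position attains both bounds.
\end{Corollary}

\begin{Remark}
By \eqref{e:final}, the rest of the spherical form of the conjecture would
follow from the inequalities $s_{j,k-1}(\OM)\leq s_{j,k}(\OM)$ for $j\leq d/2$
and $1\leq k\leq(n-d-1)/2$. Lemma~\ref{l:S} shows only that these numbers are
nonnegative, and we have not proved that they increase.
\end{Remark}

\end{document}
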